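\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{12pt}{12pt}{\normalfont}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1]{\par\medskip\noindent{\bf Proof of #1.}\par\nobreak}{\hfill$\blacksquare$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\sl #1}\par\nobreak}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
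\newcommand{\fa}{\mathfrak a}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{center}
{\LARGE\bf Primitivity of Lagrangian tori in\\[4pt] symplectic four-tori and K3 surfaces}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\small
Let $M$ be the four-torus or a K3 surface, with an arbitrary symplectic form. We prove that a Lagrangian torus in $M$ is Maslov-zero if and only if its homology class is non-zero, and that this class is then primitive. In dimension four this removes the K\"ahler-type hypothesis from a theorem of Entov and Verbitsky. In the K3 case we also prove that the complement of such a torus has no non-trivial connected finite cover. The proofs apply gauge theory to covers of $M$ branched along the torus. One ingredient is Witten's formula for the coefficient of the canonical class in the Donaldson series of a symplectic four-manifold, which we derive from Auroux's stable classification of Lefschetz fibrations.
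\end{abstract}

{\small\tableofcontents}

\section{Main results}\label{s:main}

Recall that a Lagrangian submanifold $L\subset(M,\omega)$ is {\bf Maslov-zero} if the Maslov index vanishes on $\pi_2(M,L)$. An integral homology class is {\bf primitive} if no integer greater than $1$ divides it. A symplectic form is of {\bf K\"ahler type} if some integrable complex structure is compatible with it.

We study closed symplectic four-manifolds $(M,\omega)$ with the following property:
\begin{equation}\tag{$*$}\label{star}
M\ \text{is homotopy equivalent to}\ \T^4\ \text{or to a K3 surface, and}\ c_1(M,\omega)=0.
\end{equation}
The two possibilities are called {\bf the torus case} and {\bf the K3 case}. Two comments are in order.

\medskip\noindent
- {\it Every} symplectic form on $\T^4$, or on the smooth manifold underlying a K3 surface, satisfies \eqref{star}. Indeed, $c_1$ is a Seiberg--Witten basic class \cite{T1}, and these manifolds have no non-zero basic classes.

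\medskip\noindent
- It is an open question whether all these forms are of K\"ahler type (see \cite{D4}), and also whether \eqref{star} forces the smooth structure of $M$ to be the standard one. Neither statement is used below.

\begin{theorem}\label{t:main}
Let $\omega$ be any symplectic form on $M=\T^4$ or on a K3 surface $M$. More generally, let $(M,\omega)$ satisfy \eqref{star}. For a Lagrangian torus $L\subset M$ the following are equivalent:

\smallskip\noindent (i) $L$ is Maslov-zero.

\noindent (ii) The class $[L]\in H_2(M;\Z)$ is non-zero.

\noindent (iii) The class $[L]\in H_2(M;\Z)$ is non-zero and primitive.
\end{theorem}

In the K3 case primitivity is equivalent to $H_1(M\setminus L;\Z)=0$, and more is true.

\begin{theorem}\label{t:compl}
In the K3 case, if $L$ is a Maslov-zero Lagrangian torus, then $\pi_1(M\setminus L)$ has no proper subgroup of finite index.
\end{theorem}

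Both theorems are proved in Section~\ref{s:proof}.

The implication (i)$\Rightarrow$(iii) was established by Abouzaid and Smith \cite{AS} for the standard form on a torus, and by Sheridan and Smith \cite{ShS} for certain K\"ahler forms on a K3 surface. Entov and Verbitsky \cite{EV} extended it to all K\"ahler-type forms on tori and K3 surfaces. These arguments rest on the linear structure of the torus or on homological mirror symmetry.

In the K3 case the equivalence (i)$\Leftrightarrow$(ii) is due to Smirnov \cite{Smi}. His method, like that of Ho and Li \cite{HL}, combines Luttinger surgery with Seiberg--Witten theory and needs no K\"ahler structure. Section~\ref{s:mod2} follows this method, and we claim no novelty for its K3 case. To our knowledge, the following are new: primitivity for arbitrary symplectic forms in both cases, non-vanishing for arbitrary forms on $\T^4$, and Theorem~\ref{t:compl}, even for K\"ahler forms.

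Our proof begins by showing that a Maslov-zero torus is non-zero modulo $2$. If its class is divisible by an odd prime, then $M$ has cyclic covers branched along $L$, and these covers are symplectic. In the torus case their Seiberg--Witten invariants force many twisted homology groups of $M\setminus L$ to be non-zero, and commutative algebra shows this to be impossible. In the K3 case a suitable cover would have a Donaldson invariant that ought to be an integer and is not.

\begin{remark}
Entov and Verbitsky observed that a Maslov-zero torus with zero or non-primitive class would detect a symplectic form that is not of K\"ahler type. Theorem~\ref{t:main} shows that no such torus exists in dimension four. Our methods are four-dimensional. For $\T^{2n}$ with $n\geq3$ we add nothing to \cite{EV}, and the case of arbitrary symplectic forms remains open.
\end{remark}

\begin{remark}
The condition $c_1=0$ alone does not suffice. The Kodaira--Thurston manifold is a principal $\T^2$-bundle over $\T^2$, with a symplectic form for which the fibers are Lagrangian. These fibers are Maslov-zero and null-homologous.

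Primitivity also fails for hyperk\"ahler manifolds of higher dimension. Bai and Fang \cite[Prop.~5.1]{BF} show that certain holomorphic Lagrangian fibrations have a non-primitive fiber class. After a hyperk\"ahler rotation the smooth fibers become special Lagrangian, hence Maslov-zero.
\end{remark}

We now state the results on which the proof rests, starting with the torus case.

Let $L\subset M$ be a framed torus with meridian $m$. A Lagrangian torus always carries its Lagrangian framing. The framing gives a push-off map $H_1(L;\Z)\to H_1(M\setminus L;\Z)$.

\begin{definition}
Let $p$ be a prime. A character $\rho:H_1(M\setminus L;\Z)\to\C^\times$ is {\bf $p$-admissible} if its order is a power of $p$, the element $\rho(m)$ has order exactly $p$, and $\rho$ is trivial on the push-off of $H_1(L;\Z)$.
\end{definition}

\begin{proposition}\label{p:jump}
In the torus case, let $L$ be a Lagrangian torus with $[L]\neq0$, and let $p$ be an odd prime. Then $H_1(M\setminus L;\C_\rho)\neq0$ for every $p$-admissible character $\rho$.
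\end{proposition}

The next statement is purely topological.

\begin{proposition}\label{p:alg}
Let $M$ be a closed smooth four-manifold homotopy equivalent to $\T^4$, let $L\subset M$ be a framed torus, and let $p$ be a prime. Assume that the inclusion sends a basis $a,b$ of $H_1(L;\Z)$ to $pe_1,e_2$, where $e_1,\dots,e_4$ is a basis of $H_1(M;\Z)$. Then $H_1(M\setminus L;\C_\rho)=0$ for some $p$-admissible character $\rho$.
\end{proposition}

These two propositions are proved in Section~\ref{s:torus}.

For the K3 case we need a result on Donaldson invariants. The terminology is recalled in Section~\ref{s:Dback}. For a closed oriented four-manifold $X$ put
\[
c(X):=-\tfrac14\big(7\chi(X)+11\sigma(X)\big).
\]

\begin{theorem}\label{t:coef}
Let $(X,\omega)$ be a closed symplectic four-manifold with $b^+>1$, of strong simple type. Then the canonical class $K_X$ is a Donaldson basic class, with coefficient $\pm2^{\,2-c(X)}$. Every other basic class $K$ satisfies $K\cdot[\omega]<K_X\cdot[\omega]$.
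\end{theorem}

The proof occupies Section~\ref{s:coef}. For $b_1=0$, the inequality and the non-vanishing of the coefficient were proved by Sivek \cite{Si}, following work of Donaldson and of Kronheimer and Mrowka. What we need is the exact value. It is predicted by Witten's conjecture \cite{Wi}, which G\"ottsche, Nakajima and Yoshioka \cite{GNY} proved for projective surfaces, and which Feehan and Leness \cite{FL} derived in many other cases from the $SO(3)$-monopole cobordism formula. We do not use $SO(3)$-monopoles. Our application of Theorem~\ref{t:coef} was suggested by the bound on basic classes conjectured by Mari\~no, Moore and Peradze \cite{MMP}, and serves as a substitute for that bound.

\section{Luttinger surgery and the homology class modulo 2}\label{s:mod2}

All manifolds are connected. On a closed oriented four-manifold we identify $H_2$ with $H^2$ by Poincar\'e duality.

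\subsection{Seiberg--Witten invariants}

Let $(X,\omega)$ be a closed symplectic four-manifold with $b^+>1$. For $A\in H^2(X;\Z)$, let $\SW_X(A)$ be the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $A$. This structure has first Chern class $2A-K_X$.

\begin{claim}\label{c:Taubes}
(Taubes \cite{T1,T2}) The invariants $\SW_X(0)$ and $\SW_X(K_X)$ equal $\pm1$. If $\SW_X(A)\neq0$, then $0\leq A\cdot[\omega]\leq K_X\cdot[\omega]$, and $A\cdot[\omega]=0$ only for $A=0$. Moreover, $\SW_X(A)$ agrees up to sign with the Gromov invariant $\Gr_X(A)$.
\end{claim}

The next result of Baraglia extends work of Morgan--Szab\'o \cite{MS}, Ruberman--Strle \cite{RS}, Bauer \cite{Bau} and Li \cite{Li}.

\begin{claim}\label{c:spin}
(\cite[Thms.~1.1 and 1.6]{Ba}) Let $X$ be a closed spin four-manifold with $b^+\geq2$ and $2\chi+3\sigma=0$. For a spin structure $\mathfrak s$, let $\sw(\mathfrak s)\in\F_2$ be its Seiberg--Witten invariant modulo $2$.

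\smallskip\noindent
(A) If $b^+>3$, then $\sw=0$.

\smallskip\noindent
(B) If $b^+=3$, then $\sw$ is constant. If in addition $b_1=4$ and $\sigma=0$, its value is $\langle y_1y_2y_3y_4,[X]\rangle \bmod 2$, where $y_1,\dots,y_4$ is a basis of $H^1(X;\Z)$.

\smallskip\noindent
(C) If $b^+=2$ and $b_1=3$, then $\sw$ is an affine function on the $H^1(X;\F_2)$-torsor of spin structures.
\end{claim}

\begin{lemma}\label{l:CY}
Let $(X,\omega)$ be a closed symplectic four-manifold with $b^+\geq2$ and $K_X\cdot[\omega]=0$. Then $K_X=0$ and $\dim H_1(X;\F_2)\leq 4+\sigma(X)/4$.
\end{lemma}

\begin{pf}{Lemma~\ref{l:CY}}
By Claim~\ref{c:Taubes}, $K_X=0$, and only the canonical spin$^c$ structure has a non-zero invariant. It is induced by a spin structure $\mathfrak s$, so $b^+\leq3$ by Claim~\ref{c:spin}(A). The relation $2\chi+3\sigma=0$ reads $b_1=1+b^++\sigma/4$. If $b^+=2$, then Rokhlin's theorem and the inequality $\sigma\leq b^+$ give $\sigma=0$ and $b_1=3$.

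For $\eta\in H^1(X;\F_2)$, the spin structures $\mathfrak s$ and $\mathfrak s+\eta$ induce the same spin$^c$ structure exactly when $\eta$ has an integral lift. So $\eta\mapsto\sw(\mathfrak s+\eta)$ is the characteristic function of a subspace of dimension $b_1$. By Claim~\ref{c:spin}(B),(C), this subspace has codimension at most $3-b^+$. Hence $\dim H^1(X;\F_2)\leq b_1+3-b^+=4+\sigma/4$.
\end{pf}

\subsection{The Maslov class}

{\bf From now on $(M,\omega)$ satisfies \eqref{star} and $L\subset M$ is a Lagrangian torus, unless stated otherwise.}

\medskip
Thus $b^+(M)=3$, the homology of $M$ is torsion-free, and $\dim H_1(M;\F_2)=4+\sigma(M)/4$.

Fix a Weinstein neighborhood $U=\R^2/\Z^2\times D^2$ of $L$, with coordinates $(q_1,q_2,v_1,v_2)$ and $\omega=dv_1\wedge dq_1+dv_2\wedge dq_2$. Orient $L$ by $dq_1\wedge dq_2$, and let $M_0$ be the closure of $M\setminus U$. We have $H_1(\partial U;\Z)=H_1(L;\Z)\oplus\Z m$. For any commutative coefficient ring $k$ there is an exact sequence
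\begin{equation}\label{e:pair}
H_2(M;k)\xrightarrow{\ \cdot[L]\ }k\xrightarrow{\ m\ }H_1(M_0;k)\longrightarrow H_1(M;k)\longrightarrow0 .
\end{equation}

The frame $\partial_{q_1},\partial_{q_2}$ trivializes the canonical bundle over $U$. A global trivialization $\Omega$ of the canonical bundle differs from this one by a class $\nu_\Omega\in H^1(L;\Z)$. The Maslov index of a disc with boundary $\gamma\subset L$ is $\pm2\nu_\Omega(\gamma)$. By changing $\Omega$ we can add to $\nu_\Omega$ the restriction of any class in $H^1(M;\Z)$.

For a primitive $\gamma\in H_1(L;\Z)$, Luttinger surgery \cite{ADK} produces a symplectic manifold $M_\gamma=M_0\cup U$ in which the new meridian is $m+\gamma$. The gluing map is a translation on each torus $\{v=\mathrm{const}\}$, so it preserves the frame $\partial_{q_1},\partial_{q_2}$.

The canonical class of $M_\gamma$ vanishes on $M_0$. It is therefore a multiple of the Lagrangian core of $U$, and it pairs trivially with the symplectic class. The surgery preserves $\chi$ and $\sigma$ and lowers $b_1$ by at most one, so $b^+(M_\gamma)\geq2$. Lemma~\ref{l:CY} now gives
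\begin{equation}\label{e:Lutt}
K_{M_\gamma}=0,\qquad \dim H_1(M_\gamma;\F_2)\leq\dim H_1(M;\F_2).
\end{equation}

\begin{proposition}\label{p:mod2}
(A) If $[L]\neq0$, then $\nu_\Omega=0$ for some $\Omega$.

\smallskip\noindent
(B) If $[L]=0$ in $H_2(M;\F_2)$, then for every $\Omega$ there is a class $\gamma\in H_1(L;\Z)$ which vanishes in $H_1(M;\F_2)$ and for which $\nu_\Omega(\gamma)$ is odd.
\end{proposition}

\begin{pf}{Proposition~\ref{p:mod2}}
(A) Fix $\Omega$ and a primitive $\gamma$. By \eqref{e:Lutt} the canonical bundle of $M_\gamma$ has a trivialization. On $M_0$ it differs from $\Omega$ by a class $\xi\in H^1(M_0;\Z)$. Along $m+\gamma$ it has winding number zero relative to our frame, so $\nu_\Omega(\gamma)+\xi(m+\gamma)=0$.

By \eqref{e:pair}, $m$ is a torsion class in $M_0$. Hence $\xi(m)=0$ and $\xi$ extends to $M$. So $\nu_\Omega(\gamma)$ is the value on $\gamma$ of some class in $H^1(M;\Z)$. Apply this to a basis of $H_1(L;\Z)$ that puts the map $H_1(L;\Z)\to H_1(M;\Z)$ in Smith normal form. It follows that $\nu_\Omega$ extends to $M$, which proves (A).

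(B) The trivialization $\Omega$ defines a spin structure on $M$. On $\partial U=\T^3$ it differs from the translation-invariant spin structure by the class $\eta\in H^1(\partial U;\F_2)$ with $\eta(m)=1$ and $\eta|_L=\nu_\Omega\bmod2$.

The invariant structure bounds a spin manifold of signature $\pm8$, namely the complement of a fiber in a rational elliptic surface \cite[Ch.~V]{Ki}. Since $\sigma(M_0)=\sigma(M)\equiv0\bmod16$, Rokhlin's theorem shows that it does not extend over $M_0$. So $\eta$ does not extend over $M_0$. Hence there is a class $\epsilon m+\gamma\in H_1(\partial U;\F_2)$ which vanishes in $H_1(M_0;\F_2)$ and satisfies $\epsilon+\nu_\Omega(\gamma)=1$.

By \eqref{e:pair}, $m\neq0$ in $H_1(M_0;\F_2)$. So $\gamma\neq0$, and we may lift $\gamma$ to a primitive integral class. It vanishes in $H_1(M;\F_2)$. If $\epsilon=1$, then $H_1(M_\gamma;\F_2)=H_1(M_0;\F_2)$ has dimension $\dim H_1(M;\F_2)+1$, contrary to \eqref{e:Lutt}. So $\epsilon=0$ and $\nu_\Omega(\gamma)$ is odd.
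\end{pf}

\begin{corollary}\label{c:mod2}
The torus $L$ is Maslov-zero if and only if $[L]\neq0$. In this case $[L]$ is not divisible by $2$.
\end{corollary}

\begin{pf}{Corollary~\ref{c:mod2}}
If $[L]\neq0$, then part (A) shows that $L$ is Maslov-zero. Parts (A) and (B) together show that $[L]\neq0$ modulo $2$.

Suppose that $L$ is Maslov-zero and $[L]=0$. In the K3 case $\nu_\Omega=0$, contrary to (B). In the torus case the image of $\pi_1(L)$ in $\pi_1(M)=\Z^4$ has rank at most one. After lifting $L$ to a finite cover of $M$, we may assume that this image is a direct summand. The lift is again Maslov-zero and null-homologous. Now the kernel of $H_1(L;\F_2)\to H_1(M;\F_2)$ is the reduction of the kernel of $\pi_1(L)\to\pi_1(M)$, on which $\nu_\Omega$ vanishes. This again contradicts (B).
\end{pf}

\section{Symplectic forms on branched covers}\label{s:br}

A connected cover of $M\setminus L$ of finite degree $d$ extends to a branched cover $\pi:X\to M$, where $X$ is a closed oriented four-manifold. Let us recall the local picture.

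Choose a complex coordinate $z$ on $D^2$ that is compatible with the orientations of $L$ and $M$. By the classification of covers of $\T^3$, each component $U_i$ of $\pi^{-1}(U)$ is a copy of $\T^2\times D^2$ on which
\begin{equation}\label{e:model}
\pi(\theta,z)=\big(\Phi_i\theta,\ \exp(2\pi\sqrt{-1}\,k_i\cdot\theta)\,z^{e_i}\big).
\end{equation}
Here $\Phi_i$ is an integral matrix with determinant $f_i>0$, and $k_i\in\Z^2$. The torus $L_i=\{z=0\}\subset U_i$ has square zero and covers $L$ with degree $f_i$. We call it {\bf ramified} if $e_i>1$. Note that $\sum e_if_i=d$.

The next lemma combines the perturbation of Gompf \cite{Go} with the usual symplectic structure on a branched cover \cite{Au1}.

\begin{lemma}\label{l:br}
Let $h\in H^2(X;\R)$ satisfy $h\cdot L_i>0$ for all ramified $L_i$. Then for all small $\varepsilon>0$ the class $\pi^*[\omega]+\varepsilon h$ contains a symplectic form with canonical class
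\[
K_X=\sum_i(e_i-1)L_i .
\]
\end{lemma}

\begin{pf}{Lemma~\ref{l:br}}
In this proof $i$ runs over the ramified components. Represent $h$ by a closed form $\alpha$ that equals $c_i\,\pi^*(dq_1\wedge dq_2)$ on $U_i$, where $c_i>0$. For small $\varepsilon$ the form $\omega_\varepsilon=\pi^*\omega+\varepsilon\alpha$ is symplectic outside the $U_i$. On $U_i$ we have $\omega_\varepsilon^2=\pi^*\omega^2$, which is non-negative and vanishes only along $L_i$.

On $U_i$ put $\beta=\psi(|z|)\,|z|^2\,d\arg z$, where $\psi$ is a cut-off function equal to $1$ near $0$. Extend $\beta$ by zero. Then $(d\beta)^2=0$, and $\omega_\varepsilon\wedge d\beta>0$ along $L_i$. Therefore
\begin{equation}\label{e:form}
\widetilde\omega=\pi^*\omega+\varepsilon\alpha+\delta\,d\beta
\end{equation}
is symplectic for all sufficiently small $\delta>0$.

Outside the $U_i$, a trivialization of the canonical bundle of $M$ pulls back to a trivialization of that of $X$. Inside $U_i$, the preimages of the tori $\{v=\mathrm{const}\}$ are the leaves of a foliation by $\widetilde\omega$-symplectic surfaces. The map $\pi$ is a local diffeomorphism along the leaves, and it is $z\mapsto z^{e_i}$ in the transverse direction. Since $d(z^{e_i})=e_iz^{e_i-1}dz$, the trivialization extends to a section that vanishes to order $e_i-1$ along $L_i$.
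\end{pf}

If $[L]\neq0$, the lemma applies to the pull-back of any class that is positive on $L$. Since tori have zero Euler characteristic, and $2\chi(X)+3\sigma(X)=K_X^2=0$, we get
\begin{equation}\label{e:num}
\chi(X)=d\,\chi(M),\qquad\sigma(X)=d\,\sigma(M).
\end{equation}
Also $b^+(X)\geq b^+(M)=3$.

\section{The torus case -- twisted homology of the complement}\label{s:torus}

\subsection{A parity computation and the proof of Proposition~\ref{p:jump}}

\begin{lemma}\label{l:even}
Let $[L]\neq0$ and let $p$ be an odd prime. Assume that $\pi:X\to M$ is given by $(q,z)\mapsto(q,z^p)$ on every component $U_1,\dots,U_l$ of $\pi^{-1}(U)$. Put $A=\frac{p-1}2\sum L_i$, so that $2A=K_X$. Then $\SW_X(A)$ is even.
\end{lemma}

\begin{pf}{Lemma~\ref{l:even}}
We show that $\Gr_X(A)$ is a sum of products of local counts, and then read off the local counts from an example.

Let $U'\Subset U''\Subset U$ be smaller concentric neighborhoods of $L$. In \eqref{e:form}, let $\alpha$ be the pull-back of a closed form on $M$ equal to $dq_1\wedge dq_2$ on $U$. Use the same $\beta$, supported over $U'$, in every $U_i$. Then all the $(U_i,\widetilde\omega)$ are copies of a single model $U_*$, and each $L_i$ has area $\varepsilon$.

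Fix an $\omega$-compatible almost complex structure $J_0$ on $M$ which is standard on $U$. We use $\widetilde\omega$-compatible structures $J$ that are close to $\pi^*J_0$ over $M\setminus U'$. By the monotonicity lemma there is a constant $\hbar>0$, independent of small $\varepsilon$ and $\delta$, such that every closed $J$-curve meeting $\pi^{-1}(M\setminus U'')$ has area at least $\hbar$. Put $n=l(p-1)/2$ and choose $\varepsilon$ with $n\varepsilon<\hbar$.

Every connected $J$-curve of area at most $n\varepsilon$ now lies in the interior of some $U_i$, and its class there is a positive multiple of $L_i$. If it is embedded, it is a torus of square zero. Thus $\Gr_X(A)$ counts collections of disjoint embedded tori with multiplicities. The weight of a collection is the product of the weights of its members, and the weight of a member depends only on its multiplicity and on $J$ near it \cite{T2}.

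Taubes's genericity conditions for the class $A$ involve only curves of area at most $n\varepsilon$. So they can be met by using one generic $J$ on all copies of $U_*$. For $k\leq n$, let $g_k$ be the weighted number of collections in $U_*$ whose total class is $k$ times the core. In particular $g_0=1$. Then
\begin{equation}\label{e:Gr}
\Gr_X(A)=\sum_{k_1L_1+\dots+k_lL_l=A}g_{k_1}\cdots g_{k_l},
\end{equation}
where the sum is over non-negative integers $k_i$.

Now consider $\R^2/\Z^2\times\R^2/c\Z^2$, with $c$ large and with the form $\sum dv_j\wedge dq_j$. Take a $p$-fold cyclic cover of the second factor, totally branched at $p$ distant points. This gives a branched cover $X'=\T^2\times\Sigma_g$, with $2g-2=p(p-1)$. The construction above puts on $X'$ a symplectic form containing $p$ copies of $U_*$. We may choose $\varepsilon$, $\delta$ and the generic $J$ on $U_*$ to serve for both $X$ and $X'$.

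If $F$ is the class of $\T^2\times\mathrm{pt}$, then $\SW_{X'}(kF)=\pm\binom{2g-2}{k}$; see \cite{FM}. The analogue of \eqref{e:Gr} for $X'$, together with Claim~\ref{c:Taubes}, gives
\[
\Big(\sum_k g_ks^k\Big)^p=(1+s)^{p(p-1)}\quad\text{in }\F_2[s]/(s^{n+1}).
\]
The elements of this ring with constant term $1$ form a $2$-group, and $p$ is odd. Hence $g_k\equiv\binom{p-1}k\bmod2$.

Modulo $2$, only terms with all $k_i\leq p-1$ survive in \eqref{e:Gr}. The involution $(k_i)\mapsto(p-1-k_i)$ permutes these terms and preserves their parities. It fixes a single term, which is congruent to $\binom{p-1}{(p-1)/2}^{l}$ and so is even.
\end{pf}

\begin{pf}{Proposition~\ref{p:jump}}
Let $Y\to M\setminus L$ be the cyclic cover defined by $\rho$, let $G$ be its deck group, and let $X$ be its completion. Since $\rho$ is $p$-admissible, $X$ satisfies the assumptions of Lemma~\ref{l:even}. Let $G'\subset G$ be the subgroup of order $p$. It is generated by the image of $m$, so $M'=X/G'$ is an unbranched cover of $M$. In particular $M'$ is homotopy equivalent to $\T^4$.

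Suppose that $H_1(M\setminus L;\C_\rho)=0$. The same then holds for the Galois conjugates $\rho^j$, $p\nmid j$. These are exactly the characters of $G$ that are non-trivial on $G'$. So $G'$ acts trivially on $H_1(Y;\C)$, and hence on its quotient $H_1(X;\C)$. It follows that $H^1(M';\Q)\to H^1(X;\Q)$ is an isomorphism.

Thus $b_1(X)=4$. By \eqref{e:num}, $\chi(X)=\sigma(X)=0$, so $b^+(X)=3$. The map $X\to M'$ has degree $p$. Therefore the cup product of a basis of $H^1(X;\Z)$ evaluates on $[X]$ to a divisor of $p$, which is odd.

The spin$^c$ structure in Lemma~\ref{l:even} has $c_1=0$, so it is induced by a spin structure. Its invariant is odd by Claim~\ref{c:spin}(B) and even by Lemma~\ref{l:even}. This is a contradiction.
\end{pf}

\subsection{The $p$-adic Alexander module and the proof of Proposition~\ref{p:alg}}

No symplectic form appears in this subsection. As before, $M_0$ is the complement of an open tubular neighborhood of $L$.

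\begin{pf}{Proposition~\ref{p:alg}}
Assume, to the contrary, that $H_1(M_0;\C_\rho)\neq0$ for all $p$-admissible $\rho$.

The class $[L]$ is $p$ times a primitive class. By \eqref{e:pair}, $H_1(M_0;\Z)\cong\Z^4\oplus(\Z/p)m$. Lift $e_1,\dots,e_4$ to this group, taking for $e_2$ the push-off of $b$. The push-off of $a$ is then $pe_1+km$ for some integer $k$.

Let $\zeta$ be a primitive $p$-th root of unity, let $\cO=\Z_p[\zeta]$, and let $\varpi=\zeta-1$ be its uniformizer. Consider the regular local rings
\[
S=\cO[[T_1,T_2,T_3,T_4]],\qquad\Lambda=\cO[[T_3,T_4]],
\]
of dimensions $5$ and $3$. Let $\fm$ be the maximal ideal of $S$. Define a character $\varrho:H_1(M_0;\Z)\to S^\times$ by $\varrho(e_j)=1+T_j$ and $\varrho(m)=\zeta$. Writing $u=1+T_1$, put
\[
\fa=\big(\varrho(a)-1,\ \varrho(b)-1\big),\qquad R=S/\fa=\Lambda[u]/(u^p-\zeta^{-k}).
\]
A bar will denote reduction modulo $\varpi$. For instance, $\bar R=\bar S/(T_1^p,T_2)$.

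The manifold $M_0$ is homotopy equivalent to a finite three-dimensional complex with one vertex. Let
\[
C=\big(C_3\to C_2\to C_1\to C_0=S\big)
\]
be its chain complex twisted by $\varrho$. The $C_j$ are finite free $S$-modules, and $H_0(C)=S/\fm=\F_p$. We study the module $N:=H_1(C)$.

\step{Step 1: The homology of $C$.}
The character $\bar\varrho$ is trivial on $m$, so it extends to $M$. The twisted homology groups of $M$ and of $L$ are computed by the Koszul complexes of the regular sequences $(T_1,\dots,T_4)$ and $(T_1^p,T_2)$ in $\bar S$. They are concentrated in degree $0$, where they equal $\F_p$ and $\bar R$. The sequence of the pair $(M,M_0)$ and the Thom isomorphism give
\[
H_1(\bar C)=\bar R,\qquad H_2(\bar C)=H_3(\bar C)=0 .
\]
Now use the homology sequence of $0\to C\xrightarrow{\varpi}C\to\bar C\to0$. By Nakayama's lemma, $H_2(C)=H_3(C)=0$. Moreover, $\varpi$ acts injectively on $N$, and there is an exact sequence
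\begin{equation}\label{e:Nbar}
0\to N/\varpi N\to\bar R\to\F_p\to0 .
\end{equation}

\step{Step 2: $N$ is a finite torsion-free $\Lambda$-module of rank $p$.}
By \eqref{e:Nbar}, $N/\varpi N$ is a finite torsion-free $\bar\Lambda$-module of rank $p$. Since $\Lambda$ is complete, $N$ is finite over $\Lambda$. The localization $N_{(\varpi)}$ has no $\varpi$-torsion, so it is free of rank $p$ over the discrete valuation ring $\Lambda_{(\varpi)}$.

Let $N'\subset N$ be the $\Lambda$-torsion submodule. Then $N'_{(\varpi)}=0$, so $N'/\varpi N'$ is a torsion $\bar\Lambda$-module. It embeds in $N/\varpi N$ because $N/N'$ is torsion-free. Hence it vanishes, and so $N'=0$.

\step{Step 3: $N$ is a faithful $R$-module of rank one.}
Consider the continuous $\cO$-algebra maps $\varphi:R\to\overline\Q_p$ that send $1+T_3$ and $1+T_4$ to roots of unity of $p$-power order. The image of $u$ may be any of the $p$ roots of $u^p=\zeta^{-k}$. A non-zero element of $\Lambda$ cannot vanish at all such pairs of roots of unity, by the Weierstrass preparation theorem applied to one variable at a time. So the kernels of the maps $\varphi$ have zero intersection in $R$.

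Embed the field generated by the $p$-power roots of unity in $\C$. Then each $\varphi\circ\varrho$ is a $p$-admissible character, and by assumption its first homology is non-zero. Let $\fp\subset S$ be the prime defined by $\varphi$. The only possible homology of the localized complex $C_\fp$ is $N_\fp$, so $N_\fp\neq0$. Thus $\Ann_SN\subset\fp$ for all these primes, and therefore $\Ann_SN\subset\fa$.

Let $E$ be the fraction field of $\Lambda$. The Artinian algebra $(S/\Ann_SN)\otimes_\Lambda E$ acts faithfully on $N\otimes_\Lambda E$. It also surjects onto $R\otimes_\Lambda E$, which is a product of fields of total degree $p$ over $E$. Each of these fields is therefore a composition factor of $N\otimes_\Lambda E$. That module has dimension $p$, so each field occurs exactly once and nothing else occurs. Hence $N\otimes_\Lambda E\cong R\otimes_\Lambda E$ as $S$-modules. Since $N$ is torsion-free, the claim follows.

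\step{Step 4: $N$ is invertible on the punctured spectrum $V=\Spec R\setminus\{\fm\}$.}
Let $\fp\in V$. If $\varpi\in\fp$, then $N_\fp$ is cyclic by \eqref{e:Nbar}. Being faithful, it is free of rank one.

If $\varpi\notin\fp$, then $R_\fp$ is regular, because $R[1/p]$ is \'etale over $\Lambda[1/p]$. The complex $C_\fp$ has homology only in degree $1$, so $N_\fp$ has projective dimension at most $2$ over $S_\fp$. By the Auslander--Buchsbaum formula,
\[
\operatorname{depth}N_\fp\geq\dim S_\fp-2=\dim R_\fp .
\]
So $N_\fp$ is free over $R_\fp$, and its rank is one by Step 3.

\step{Step 5: Two computations of the local cohomology group $H^2_\fm(N)$.}
The ring $R$ has a finite filtration by ideals whose graded pieces are isomorphic to regular quotient rings $R'$ of dimension $3$. Indeed, if $p\nmid k$, then $R=\Z_p[\zeta_{p^2}][[T_3,T_4]]$ is itself regular. If $p\mid k$, use the ideals generated by the partial products of $u^p-1=\prod_j(u-\zeta^j)$. The graded pieces are then the rings $R/(u-\zeta^j)\cong\Lambda$.

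Tensor this filtration with the line bundle that $N$ defines on $V$. The graded pieces become line bundles on the punctured spectra $V'$ of the rings $R'$. They are trivial because $R'$ is factorial, and $H^1(V',\cO_{V'})=H^2_\fm(R')=0$ because $R'$ has depth $3$. Therefore
\[
H^2_\fm(N)=H^1(V,N)=0 .
\]

On the other hand, let $W$ be the cokernel of $C_2\to C_1$. By Step 1 there are exact sequences
\[
0\to C_3\to C_2\to C_1\to W\to0,\qquad 0\to N\to W\to\fm\to0 .
\]
The first shows that $W$ has depth at least $5-2=3$. The second then gives
\[
H^2_\fm(N)\cong H^1_\fm(\fm)\cong H^0_\fm(S/\fm)=\F_p .
\]
The two computations contradict each other.
\end{pf}

\section{Donaldson invariants of symplectic four-manifolds}\label{s:Don}

\subsection{Basic classes}\label{s:Dback}

Let $X$ be a closed oriented four-manifold with $b^+>1$ and $b^+-b_1$ odd, and let $Q$ be its intersection form. For $w\in H^2(X;\Z)$, the Donaldson invariant $D^w_X$ is a linear function on $\operatorname{Sym}(H_0\oplus H_2)\otimes\bigwedge H_1$. As in \cite{KM1}, it is defined using $U(2)$-bundles with $c_1=w$ and gauge transformations of determinant one.

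Let $x$ be the class of a point and let $h_1,\dots,h_j\in H_2$. Then
\begin{equation}\label{e:deg}
D^w_X(h_1\cdots h_jx^l)=0\quad\text{unless}\quad j+2l\equiv d_0\bmod4,
\end{equation}
where $d_0=-w^2-\frac32(1-b_1+b^+)$.

The manifold $X$ is of {\bf strong simple type} if $D^w_X$ vanishes on the ideal generated by $x^2-4$ and $H_1(X)$. Its {\bf Donaldson series} is then $\DD^w_X(h)=D^w_X\big((1+x/2)e^h\big)$. The following results of Mu\~noz extend those of Kronheimer and Mrowka \cite{KM1} to the case $b_1>0$.

\begin{claim}\label{c:Munoz}
(A) (\cite[Thm.~2]{Mu2}) If $X$ is of strong simple type, then
\[
\DD^w_X(h)=e^{Q(h)/2}\sum_K(-1)^{(w^2+K\cdot w)/2}\beta_K\,e^{K\cdot h}.
\]
The sum is over a finite set of characteristic classes $K\in H^2(X;\Z)/\text{torsion}$, called the {\bf basic classes}. This set is symmetric under $K\mapsto-K$. The {\bf coefficients} $\beta_K$ are non-zero rational numbers independent of $w$. Every embedded surface $\Sigma$ of genus $g$ with $\Sigma^2>0$ satisfies $|K\cdot\Sigma|+\Sigma^2\leq2g-2$.

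\smallskip\noindent
(B) (A special case of \cite[Thm.~1.6]{Mu3}) If $\Sigma\subset X$ is an embedded surface of genus $g$ with $\Sigma^2=2g-2>0$, then $D^w_X$ vanishes on the ideal generated by $x^2-4$ and the image of $H_1(\Sigma)$.
\end{claim}

We will also use the Donaldson series of the simply connected elliptic surfaces $E(j)$, $j\geq2$, without multiple fibers. If $f$ is the fiber class, then \cite{FS2}
\begin{equation}\label{e:En}
\DD^0_{E(j)}=e^{Q/2}\sinh^{j-2}(f).
\end{equation}
Since $K_{E(j)}=(j-2)f$ and $c(E(j))=j$, Theorem~\ref{t:coef} holds for $E(j)$.

\subsection{Lefschetz fibrations and the proof of Theorem~\ref{t:coef}}\label{s:coef}

Fix a surface $\Sigma$ of genus $g\geq3$. Let $I_g$ be the instanton Floer homology of $S^1\times\Sigma$ with complex coefficients. We use the $U(2)$-bundle with determinant dual to $S^1\times\mathrm{pt}$, and gauge transformations of determinant one.

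\begin{claim}\label{c:Floer}
(\cite{Mu1}, in the form given in \cite[Sect.~7.2]{KM2}) The joint eigenvalues of the commuting operators $\mu(\Sigma),\mu(x)$ on $I_g$ are $(2k,2)$ and $(2k\sqrt{-1},-2)$, where $|k|\leq g-1$. The joint generalized eigenspace $I_g^{\rm top}$ for $(2g-2,2)$ is one-dimensional.
\end{claim}

In this subsection a {\bf fibration} is a genus $g$ Lefschetz fibration $Z\to S^2$ with non-separating vanishing cycles and a chosen section $s$. It corresponds to a factorization of a power of the boundary twist into positive Dehn twists, in the mapping class group of a genus $g$ surface with one boundary component. Fiber sum corresponds to concatenation of factorizations. The vector
\[
\tau(Z)=\big(\chi(Z)+4g-4,\ \sigma(Z),\ -s^2\big)\in\Z^3
\]
is additive under fiber sums.

\begin{claim}\label{c:Auroux}
(Auroux \cite[Thm.~2 and its proof]{Au2}) There is a fibration $Z_0$ with the following property. If $\tau(Z)=\tau(Z')$, then $Z$ and $Z'$ become isomorphic, as fibrations with section, after fiber sum with the same number of copies of $Z_0$.
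\end{claim}

\begin{pf}{Theorem~\ref{t:coef}}
\step{Step 1: The inequality.}
Let $K$ be a basic class. If $[\omega]$ is rational, a large multiple of it is represented by a connected symplectic surface \cite{D1}. The adjunction formula and Claim~\ref{c:Munoz}(A) then give $K\cdot[\omega]\leq K_X\cdot[\omega]$.

The classes of symplectic forms close to $\omega$ fill a neighborhood of $[\omega]$, and these forms have the same canonical class. So, for any $\omega$, the linear function $K_X-K$ is non-negative on a neighborhood of $[\omega]$. It is therefore positive at $[\omega]$ unless $K=K_X$.

We may now assume that $[\omega]$ is integral. Let $\beta$ be the coefficient of $K_X$, with $\beta=0$ if $K_X$ is not basic.

\step{Step 2: A multiplicative invariant of fibrations.}
Removing neighborhoods of two regular fibers turns a fibration $Z$ into a cobordism from $S^1\times\Sigma$ to itself. Take $w$ dual to the section. The cobordism induces an endomorphism of $I_g$, defined up to sign, which commutes with $\mu(\Sigma)$ and $\mu(x)$. Let $\lambda(Z)\geq0$ be the absolute value of the scalar by which it acts on $I_g^{\rm top}$.

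Diffeomorphisms of $(\Sigma,\mathrm{pt})$ act on the rational line $I_g^{\rm top}$ preserving a lattice, hence by $\pm1$. So $\lambda(Z)$ does not depend on the identifications of the boundary. The composition law for cobordisms \cite{D3} shows that $\lambda$ is multiplicative under fiber sums.

Let $P$ be a polynomial such that $P(\mu(\Sigma),\mu(x))$ is the spectral projection onto $I_g^{\rm top}$. Let $F$ be the fiber class of $Z$. If $b^+(Z)>1$, the gluing formula gives
\begin{equation}\label{e:glue}
\big|D^w_Z\big(P(F,x)\big)\big|=\kappa_g\,\lambda(Z).
\end{equation}
Here $\kappa_g$ depends only on $g$: it comes from pairing the $I_g^{\rm top}$-components of the relative invariants of two copies of $D^2\times\Sigma$.

\step{Step 3: Pencils.}
For large even $k$, the manifold $X$ has a Lefschetz pencil of surfaces in the class $H=k[\omega]$ with irreducible fibers \cite{D2,Sm}. Its genus satisfies $2g-2=H^2+K_X\cdot H$. We choose $k$ so that $g$ is large and $g-1$ is divisible by $12$.

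Blow up the $B=H^2$ base points. We obtain a fibration $Z$ with exceptional spheres $E_1,\dots,E_B$ and fiber class $F=H-\sum E_i$. Take $E_1$ as the section. By the blow-up formula \cite{FS1,Mu2}, $Z$ is of strong simple type, and
\[
\DD^w_Z(tF)=\pm\sinh t\,\cosh^{B-1}t\,\sum_K\beta_K\,e^{tK\cdot H}.
\]
By Step 1, the coefficient of $e^{(2g-2)t}$ in this expression is $\pm2^{-B}\beta$. All its exponents are even and have absolute value at most $2g-2$. By \eqref{e:deg} and the simple type condition,
\[
D^w_Z(e^{tF+t'x})=\tfrac12\,e^{2t'}\,\DD^w_Z(tF)+\tfrac12\,(\sqrt{-1})^{-d_0}e^{-2t'}\,\DD^w_Z(\sqrt{-1}\,tF).
\]
Thus the left-hand side of \eqref{e:glue} equals $2^{-B-1}|\beta|$. Since $c(Z)=c(X)+B$, the equality $|\beta|=2^{2-c(X)}$ is equivalent to
\begin{equation}\label{e:goal}
\kappa_g\,\lambda(Z)=2^{\,1-c(Z)} .
\end{equation}

\step{Step 4: Three examples of genus $g$.}
Realize $E(j)$ as a smooth Weierstrass fibration, with fiber $f$ and a section $s_0$ of square $-j$. For $r\geq3$ and large $l$ the class $H=rs_0+lf$ is very ample. A generic pencil in $|H|$ is a Lefschetz pencil. Its vanishing cycles are conjugate under the monodromy and generate the first homology of the fiber \cite{La}, so they are non-separating.

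For $(j,r)=(2,3),(4,3),(4,4)$, the genus of this pencil is respectively
\[
1+(3l-9),\qquad1+(3l-15),\qquad1+(4l-28).
\]
In each case we can choose $l$ to make it equal to $g$. The numbers $B$ of base points are then $2g-2$, $2g-8$ and $2g-10$.

Let $Z_1,Z_2,Z_3$ be the resulting fibrations. They have $\chi=12j+B$, $\sigma=-8j-B$ and $s^2=-1$. The three points $(j,B)$ are not collinear, so the vectors $\tau(Z_i)$ form a basis of $\Q^3$. By \eqref{e:En} and Step 3, each $Z_i$ satisfies \eqref{e:goal}. In particular $\kappa_g\neq0$ and $\lambda(Z_i)\neq0$.

\step{Step 5: Comparison.}
We first check that $\lambda(Z_0)\neq0$. Let $t_1\cdots t_N$ be the factorization of $Z_0$. All non-separating Dehn twists are conjugate, so for each $i$ some conjugate of the factorization of $Z_1$ begins with $t_i$. Concatenate these $N$ conjugates. Then use Hurwitz moves to bring $t_1,\dots,t_N$ to the front, conjugating only the other factors. This exhibits a twisted fiber sum of $N$ copies of $Z_1$ as the fiber sum of $Z_0$ and another fibration $Z_0'$. Hence
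\[
\lambda(Z_0)\lambda(Z_0')=\lambda(Z_1)^N\neq0.
\]

By Claim~\ref{c:Auroux} and multiplicativity, $\lambda$ now depends only on $\tau$. Write $\tau(Z)=\sum r_i\tau(Z_i)$ with $r_i\in\Q$. The last coordinate gives $\sum r_i=1$. Clear denominators and move the negative terms to the left. Both sides become values of $\tau$ on fiber sums, so $\lambda(Z)=\prod\lambda(Z_i)^{r_i}$. As $c$ is an affine function of $\tau$,
\[
\kappa_g\lambda(Z)=\prod_i\big(\kappa_g\lambda(Z_i)\big)^{r_i}=2^{\,1-\sum r_ic(Z_i)}=2^{\,1-c(Z)}.
\]
This is \eqref{e:goal}.
\end{pf}

\subsection{Integrality}

Let $\Z_{(2)}$ be the ring of rational numbers with odd denominator, and let $\ord_2$ be the $2$-adic valuation.

We recall a standard fact about the definition of the invariants \cite[Sect.~9.2]{DK}, \cite[Sect.~2]{KM1}. If $w^2\not\equiv0\bmod4$, and $h_1,\dots,h_j$ are integral classes with all $w\cdot h_i$ even, then
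\begin{equation}\label{e:int}
D^w_X(h_1\cdots h_j)\in\Z .
\end{equation}
Indeed, $p_1\equiv w^2\bmod4$ is non-zero for every $SO(3)$-bundle involved. So no stratum of the Uhlenbeck compactification contains flat connections, and the invariant is defined directly, without blowing up. On a surface representing $h_i$, the $U(2)$-bundle has even degree and can be twisted into an $SU(2)$-bundle. Hence $\mu(h_i)$ is the first Chern class of a determinant line bundle. The invariant is the signed number of common zeros of generic sections of these line bundles on the moduli space.

\begin{proposition}\label{p:int}
Let $X$ be as in Theorem~\ref{t:coef}, with $b_2>6$. Let $h\in H_2(X;\Z)$ and put $n=K_X\cdot h$. Assume that:

\smallskip\noindent
(a) every basic class $K\neq K_X$ satisfies $K\cdot h<n$;

\noindent
(b) $h$ and the basic classes span a subspace of dimension less than $b_2/2$.

\smallskip\noindent
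Then $n\geq0$ and $c(X)-2\leq n+\ord_2(n!)$.
\end{proposition}

\begin{pf}{Proposition~\ref{p:int}}
Let $\Gamma=H_2(X;\Z)/\text{torsion}$. The intersection form on $\Gamma/2\Gamma$ is non-degenerate, so it does not vanish on any subspace of dimension greater than $b_2/2$. By (b), there are $y_1,y_2\in\Gamma$, orthogonal to $h$ and to all basic classes, with $y_1\cdot y_2$ odd.

Since $b_2-3>b_2/2$, there are also $w_1,w_2$ with $w_1\cdot w_2$ odd that pair evenly with $h,y_1,y_2$. At least one of $w_1,w_2,w_1+w_2$ has a square that is not divisible by $4$. Call this class $w$.

Write $\DD^w_X(th)=\sum a_jt^j/j!$. We claim that $a_j\in\Z_{(2)}$ for all $j$. By \eqref{e:deg}, $a_j=0$ if $j-d_0$ is odd. If $j\equiv d_0\bmod4$, then $a_j=D^w_X(h^j)$ is an integer by \eqref{e:int}. For the remaining case, differentiate the formula in Claim~\ref{c:Munoz}(A) in the directions $y_1$ and $y_2$. This gives
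\[
D^w_X\big((1+x/2)\,y_1y_2\,e^{th}\big)=(y_1\cdot y_2)\,\DD^w_X(th).
\]
So for $j\equiv d_0+2\bmod4$, the number $(y_1\cdot y_2)a_j=D^w_X(y_1y_2h^j)$ is an integer by \eqref{e:int}. This proves the claim.

All derivatives of $e^{-t^2Q(h)/2}$ at $t=0$ are integers. By the Leibniz rule, all derivatives of $e^{-t^2Q(h)/2}\,\DD^w_X(th)$ at $t=0$ lie in $\Z_{(2)}$. In other words,
\[
\sum_K(-1)^{(w^2+K\cdot w)/2}\beta_K\,\phi(K\cdot h)\in\Z_{(2)}\quad\text{for every }\phi\in\Z[t].
\]

The basic classes are characteristic, and their set is symmetric. So (a) shows that $n\geq0$, and that $K\cdot h\in\{n-2,n-4,\dots,-n\}$ for $K\neq K_X$. Take $\phi(t)=\prod_{i=1}^n(t-n+2i)$. Only the term of $K_X$ survives, and by Theorem~\ref{t:coef} it equals $\pm2^{2-c(X)}\,2^n\,n!$. This number lies in $\Z_{(2)}$, which is the required inequality.
\end{pf}

\section{The K3 case -- finite covers of the complement}\label{s:K3}

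{\bf In this section we are in the K3 case, and $[L]\neq0$.}

\medskip
Let $\pi:X\to M$ be the completion of a connected cover of $M\setminus L$ of degree $d$. We keep the notation of Section~\ref{s:br}. By \eqref{e:num},
\begin{equation}\label{e:K3num}
\chi(X)=24d,\qquad\sigma(X)=-16d,\qquad c(X)=2d,\qquad b_2(X)\geq24d-2 .
\end{equation}
We do not know in advance that $b_1(X)=0$. This is the reason for the next lemma.

\begin{lemma}\label{l:sst}
The manifold $X$ is of strong simple type.
\end{lemma}

\begin{pf}{Lemma~\ref{l:sst}}
The statement does not involve $\omega$. So we may add to $\omega$ a small closed form vanishing near $L$, and rescale, to make its class in $H^2(M,L;\R)$ integral. Then $L$ is a Bohr--Sommerfeld Lagrangian, and still $c_1=0$.

A theorem of V\'erine \cite{Ve} now provides a symplectic hyperplane section $\Sigma\subset M\setminus L$ and an exhausting function on $M\setminus\Sigma$ with the following properties. It has a Liouville pseudogradient, it has a Morse--Bott minimum along $L$, and its other critical points are non-degenerate and finite in number. These critical points have index at most $2$. So a generic loop in $M\setminus L$ misses their stable manifolds, and the flow pushes it into a tubular neighborhood of the connected surface $\Sigma$. Hence $\pi_1(\Sigma)\to\pi_1(M\setminus L)$ is surjective.

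It follows that $\widetilde\Sigma=\pi^{-1}(\Sigma)$ is connected and that $\pi_1(\widetilde\Sigma)\to\pi_1(X)$ is surjective. Since $K_M=0$, we have $\Sigma^2=2g(\Sigma)-2>0$. The same relation holds for the unbranched cover $\widetilde\Sigma$. Now apply Claim~\ref{c:Munoz}(B).
\end{pf}

\begin{proposition}\label{p:K3}
If some $h\in H_2(X;\Z)$ satisfies $h\cdot L_i=f_i$ for all $i$, then $d=1$.
\end{proposition}

\begin{pf}{Proposition~\ref{p:K3}}
Let $K\neq K_X$ be a basic class, and let $h'$ be any real class that is positive on the ramified tori. Note that $K_X\cdot\pi^*[\omega]=0$, because $L$ is Lagrangian. By Lemmas~\ref{l:br} and~\ref{l:sst} and Theorem~\ref{t:coef}, for all small $\varepsilon>0$,
\[
\big|K\cdot(\pi^*[\omega]+\varepsilon h')\big|\leq\varepsilon\,K_X\cdot h',\qquad
K\cdot(\pi^*[\omega]+\varepsilon h')<\varepsilon\,K_X\cdot h' .
\]
Letting $\varepsilon\to0$ in the first inequality gives $K\cdot\pi^*[\omega]=0$. The second then gives $K\cdot h'<K_X\cdot h'$. For $h'=h$ this is assumption (a) of Proposition~\ref{p:int}.

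Next take $h'=h+ty$, where $t\in\R$ is arbitrary and $y$ is orthogonal to all the ramified tori. We get $K\cdot y=0$. So all basic classes lie in the span of the ramified tori, of which there are at most $d/2$. By \eqref{e:K3num}, assumption (b) holds as well, and $b_2>6$.

Finally,
\[
n=K_X\cdot h=\sum(e_i-1)f_i=d-\sum f_i\leq d-1 .
\]
If $d\geq2$, Proposition~\ref{p:int} yields
\[
2d-2\leq(d-1)+\ord_2\big((d-1)!\big)\leq(d-1)+(d-2),
\]
which is false.
\end{pf}

Let $k\geq1$ be the divisibility of $[L]$. By \eqref{e:pair}, $H_1(M\setminus L;\Z)$ is cyclic of order $k$ and generated by $m$. For $r\mid k$, let $X_r\to M$ be the corresponding cyclic branched cover of degree $r$. The preimage of $L$ in $X_r$ is a single torus $L^{(r)}$, which projects diffeomorphically to $L$.

\begin{lemma}\label{l:dual}
Some class $h\in H_2(X_k;\Z)$ satisfies $h\cdot L^{(k)}=1$.
\end{lemma}

\begin{pf}{Lemma~\ref{l:dual}}
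Let $\delta_r\Z$ be the set of intersection numbers of integral classes with $L^{(r)}$. Pulling classes back along $X_k\to X_r$ shows that $\delta_k$ divides $\delta_r$. In particular $\delta_k$ divides $\delta_1=k$.

Let $\ell$ be a prime factor of $k$, and let $r$ be the largest power of $\ell$ dividing $k$. It suffices to show that $\ell\nmid\delta_r$. As in \eqref{e:pair}, $\delta_r$ is the order of the meridian in $H_1(X_r\setminus L^{(r)};\Z)$. So it is enough to prove that $H_1(X_r\setminus L^{(r)};\F_\ell)=0$.

Put $G=\pi_1(M\setminus L)$ and $G'=\pi_1(X_r\setminus L^{(r)})$. Let $G''$ be the kernel of $G'\to H_1(G';\F_\ell)$. It is normal in $G$, and $G/G''$ is a finite $\ell$-group with cyclic abelianization. Such a group is cyclic. So it is a quotient of $\Z/k$, and its order is at most $r$. Since $G'$ has index $r$, we conclude that $G''=G'$.
\end{pf}

\section{Proof of the main theorem}\label{s:proof}

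Here is the statement once more.

\medskip\noindent
{\bf Theorem (= Theorem~\ref{t:main}):} Let $(M,\omega)$ satisfy \eqref{star} and let $L\subset M$ be a Lagrangian torus. Then $L$ is Maslov-zero if and only if $[L]\neq0$, and this holds if and only if $[L]$ is non-zero and primitive.

\medskip
The first equivalence is contained in Corollary~\ref{c:mod2}. It remains to show that $[L]$ is primitive whenever it is non-zero.

\begin{pf}{Theorem~\ref{t:main} -- the torus case}
Since $[L]\neq0$, the map $H_1(L;\Z)\to H_1(M;\Z)$ is injective. In suitable bases it sends $a,b$ to $d_1e_1,d_2e_2$, with $d_1,d_2>0$. The divisibility of $[L]$ is $d_1d_2$, and it is odd by Corollary~\ref{c:mod2}.

Suppose that $[L]$ is not primitive. After reordering, we may assume that an odd prime $p$ divides $d_1$. Let $M'\to M$ be the finite cover corresponding to the subgroup of $\pi_1(M)$ with basis
\[
e_1'=(d_1/p)e_1,\qquad e_2'=d_2e_2,\qquad e_3'=e_3,\qquad e_4'=e_4 .
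\]
With the lifted symplectic form, $M'$ satisfies \eqref{star}. The torus $L$ lifts to a Lagrangian torus $L'\subset M'$, whose inclusion sends $a,b$ to $pe_1',e_2'$. In particular $[L']\neq0$.

By Proposition~\ref{p:alg}, some $p$-admissible character $\rho$ has $H_1(M'\setminus L';\C_\rho)=0$. By Proposition~\ref{p:jump}, no such character exists. Hence $[L]$ is primitive.
\end{pf}

\begin{pf}{Theorem~\ref{t:main} -- the K3 case}
Let $k$ be the divisibility of $[L]$. By Lemma~\ref{l:dual}, the branched cover $X_k\to M$ of degree $k$ satisfies the assumption of Proposition~\ref{p:K3}. Hence $k=1$.
\end{pf}

\begin{pf}{Theorem~\ref{t:compl}}
By Theorem~\ref{t:main} and Poincar\'e duality, there is a class $h_0\in H^2(M;\Z)$ with $h_0\cdot L=1$. A subgroup of index $d$ in $\pi_1(M\setminus L)$ defines a branched cover $\pi:X\to M$ of degree $d$. The class $h=\pi^*h_0$ satisfies $h\cdot L_i=f_i$ for all $i$. By Proposition~\ref{p:K3}, $d=1$.
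\end{pf}

\end{document}
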